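\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\End}{End}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\db}{\bar{\partial}}

\begin{document}
\title[Sections of rationally connected fibrations]
{Sections of rationally connected fibrations on non-K\"{a}hler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider holomorphic maps from compact complex manifolds onto curves that
have a smooth, projective, rationally connected fibre. The total space is not
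assumed to be algebraic or K\"{a}hler. We prove that such a map has a
holomorphic section exactly when each fibre has a component of multiplicity
one. In particular, the theorem of Graber, Harris, and Starr holds for all
smooth families and for all locally projective ones. We also show that every
action of a cocompact Fuchsian group on a rationally connected variety by
birational transformations admits non-constant equivariant holomorphic maps
from the disc.
\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with holomorphic sections of fibrations
$f:X\to C$, where $X$ is a compact complex manifold, $C$ is a compact Riemann
surface, and the fibres are rationally connected. A projective manifold is
called {\em rationally connected} if two general points on it lie on a rational
curve; rational varieties and Fano manifolds are the standard examples.
The manifold $X$ need not be algebraic, even if $f$ is a submersion whose
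fibres are all projective rational surfaces. Indeed, any automorphism of the
fibre can occur as monodromy, and $X$ is not bimeromorphic to a K\"{a}hler
manifold once the monodromy acts on cohomology through an infinite group.

For projective $X$, the existence problem has a complete answer. Graber,
Harris, and Starr proved that $f$ always has a section \cite{GHS}, and de Jong
and Starr extended their theorem to positive characteristic \cite{dJS}.
By the work of Koll\'{a}r, Miyaoka, and Mori \cite{KMM}, one can moreover
prescribe the values of the section in finitely many smooth fibres; finer
approximation properties are studied in \cite{HT,BW}. The K\"{a}hler case is
no more general, since $X$ carries no holomorphic $2$-forms and is then
projective by Kodaira's criterion.

The situation is different for non-K\"{a}hler manifolds. The proof in
\cite{GHS} starts from a curve in $X$ that dominates $C$ and degenerates it
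within a compact space of stable maps. Without a polarisation, there is no
evident source of such curves, and their moduli spaces need not be compact.
The existence results that we know from the literature concern special
monodromy. Poincar\'{e}'s zetafuchsian functions deal with linear
representations \cite{Po}. Picard constructed periodic meromorphic functions
that undergo a given Cremona transformation under a second translation
\cite{Pi}; here the base is an elliptic curve and the monodromy is cyclic.
For maps into a fixed almost complex manifold containing enough rational
curves, a Runge theorem is due to Gournay \cite{Go}, following Donaldson
\cite{Do}.

We show here that global algebraicity plays no role. If one smooth fibre of $f$
is projective and rationally connected, then $f$ has a holomorphic section if
and only if it has one near each point of $C$ (Theorem \ref{main}). This local
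condition holds for every smooth family and every locally projective family,
whatever the monodromy. Even without it, any finite subset of $X$ lies on an
irreducible curve dominating $C$. The same method solves the problem of
Poincar\'{e} and Picard for all cocompact groups and all birational actions on
rationally connected varieties (Theorem \ref{picard}).

Section two collects the facts about rational curves that we need and gives
examples. In section three, we turn smooth sections of an arbitrary holomorphic
submersion into holomorphic ones. The idea of cancelling the failure of
holomorphicity by attaching many small rational curves is that of
\cite{Do,Go}. We attach them by an explicit formula, using a variant of
Gromov's sprays \cite{Gr}, so that only a semilinear equation with bounded
coefficients remains to be solved. The last section contains the applications
to fibrations and to birational monodromy.

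\section{Preliminaries}

\subsection{Notation}
The following conventions are used throughout.

\begin{itemize}
\item
$C$ is a compact connected Riemann surface, with a fixed Riemannian metric.

\item
For a holomorphic submersion $f:Z\to C$, the vertical tangent bundle is denoted
by $T_f$, and its rank by $n\geq1$.

\item
If $s$ is a section of $f$ of Sobolev class $W^{1,4}$, then $\db s$ is the
antilinear part of $ds$. It is a $(0,1)$-form with values in $s^\ast T_f$.
Such a section is continuous, and it is holomorphic if and only if $\db s=0$.

\item
The manifolds denoted by $Z$, $Z^0$, and $\hat F$ are allowed to be neither
Hausdorff nor second countable. This is only needed in section \ref{birational}.
\end{itemize}

\subsection{Rationally connected manifolds}\label{facts}
A holomorphic map $\phi$ from $\PP^1$ to a complex manifold $F$ is a
{\em very free curve} if $\phi^\ast T_F$ is a sum of line bundles of positive
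degree. We use the following known results.

(i) Every point of a rationally connected projective manifold lies on a very
free curve \cite[IV.3.9]{Ko}.

(ii) Such a manifold $F$ is simply connected, and $H^q(F,\cO_F)=0$ for $q>0$
\cite{Ca,KMM}.

(iii) In a smooth projective family over a connected base, if one fibre is
rationally connected, then all are \cite[IV.3.11]{Ko}.

(iv) A smooth projective rationally connected variety over $\CC((t))$ has a
rational point. This is a consequence of \cite{GHS}; see
\cite[Th\'{e}or\`{e}me 7.5]{CT}.

By a {\em rationally connected fibration} we mean a surjective holomorphic map
$f:X\to C$ from a compact connected complex manifold such that the fibre over
at least one regular value is projective and rationally connected. The regular
values with this property are called {\em good}.

\begin{lemma}\label{good values}
For every rationally connected fibration, there is a finite set
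$\Sigma\subset C$ such that each compact subset of $C\setminus\Sigma$ contains
only finitely many points that are not good.
\end{lemma}

\begin{proof}
Let $z_0$ be a good point, with fibre $F$. By (ii) and Grauert's
semicontinuity theorem, there is a non-empty finite set $\Sigma\not\ni z_0$
outside of which the fibres are smooth and have $H^1(\cO)=H^2(\cO)=0$.
Let $g:Y\to S$ be the pullback of $f$ to the universal cover of
$C\setminus\Sigma$, and identify $F$ with a fibre of $g$. Since $S$ is Stein and
contractible, we have $H^2(Y,\cO_Y)=0$ and $H^2(Y,\ZZ)=H^2(F,\ZZ)$. As
$H^1(F,\cO_F)=0$, every line bundle on $F$ therefore extends to $Y$.

Choose a line bundle $\mathcal{A}$ on $Y$ whose restriction to $F$ is very ample
and has no higher cohomology. By base change and Cartan's Theorem B, a basis of
$H^0(F,\mathcal{A}|_F)$ extends to sections on $Y$. Each point of the blow-up of
$Y\times_SY$ along the diagonal determines a subscheme $\zeta$ of length two in
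a fibre of $g$. The points where our sections fail to span
$H^0(\zeta,\mathcal{A}|_\zeta)$ form an analytic set, which is proper over $S$.
Its image in $S$ is analytic and misses the point below $F$, so it is discrete.
Over the complement of this image, which is connected, the sections embed the
fibres in projective space. These fibres are rationally connected by (iii).
The lemma follows on lifting small closed discs from $C\setminus\Sigma$ to $S$.
\end{proof}

\begin{example}\label{suspension}
Let $F$ be a projective rational surface and let $\rho:\pi_1(C)\to\Aut(F)$ be a
representation whose image in $GL(H^2(F,\ZZ))$ is infinite. Such
representations exist whenever $C$ has positive genus, and in genus at least two
the image can be a non-abelian free group; see \cite{CD} for surfaces with large
automorphism groups. The quotient
\[ X:=(\tilde C\times F)/\pi_1(C) \]
is a smooth, locally projective, rationally connected fibration over $C$.

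The manifold $X$ is not bimeromorphic to a K\"{a}hler manifold. Otherwise it
would have a K\"{a}hler modification, and the direct image of a K\"{a}hler class
would restrict on a general fibre to an invariant class of positive square.
By the Hodge index theorem, the monodromy on $H^2(F,\ZZ)$ would then be finite.
\end{example}

\subsection{Rational sprays}
Let $f:Z\to C$ be a holomorphic submersion. A {\em rational spray} on an open
set $W\subset Z$ is a holomorphic map
\[ \Phi:W\times\PP^1\to Z \quad\text{such that}\quad
   f(\Phi(x,t))=f(x) \quad\text{and}\quad \Phi(x,0)=x. \]
Its {\em field} is the vertical vector field $\partial_t\Phi(x,0)$.
We call a point $x\in Z$ {\em mobile} if the fields of the rational sprays
defined near $x$ span $T_{f,x}$.

\begin{lemma}\label{sprays}
Suppose that $x$ lies on a very free curve in its fibre, and that this curve has
a Hausdorff neighbourhood in $Z$. Then $x$ is mobile.
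\end{lemma}

\begin{proof}
Let $\phi$ be the curve, with $\phi(0)=x$. The exact sequence
\[ 0\to\phi^\ast T_f\to\phi^\ast T_Z\to\cO_{\PP^1}\to0 \]
gives $H^1(\phi^\ast T_Z)=0$. By Kodaira's theorem \cite{Kd}, applied to the
graph of $\phi$, the holomorphic maps $\PP^1\to Z$ near $\phi$ form a complex
manifold $M$ whose tangent space at $\phi$ is $H^0(\phi^\ast T_Z)$. Each of these
maps lies in a fibre, since its composition with $f$ takes values in a disc.
We therefore have a holomorphic map over $C$,
\[ j:M\to T_f,\qquad \psi\mapsto\psi'(0). \]
The projection $M\to C$ is a submersion at $\phi$ because
$H^1(\phi^\ast T_f)=0$. Along its fibre, the differential of $j$ sends a section
of $\phi^\ast T_f$ to its $1$-jet at $0$, and this is onto because
$H^1(\phi^\ast T_f(-2))=0$. Hence $j$ has a holomorphic right inverse $\sigma$ on
a neighbourhood of $\phi'(0)$. Any holomorphic vertical vector field $\xi$ near
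$x$ with values in this neighbourhood is the field of the spray
$\Phi(x',t)=\sigma(\xi(x'))(t)$. The possible values $\xi(x)$ form a non-empty
open subset of $T_{f,x}$, so they span it.
\end{proof}

\section{Holomorphic sections of submersions}

Throughout this section, $f:Z\to C$ is a holomorphic submersion, not necessarily
proper, and $K\neq C$ is a compact subset of $C$, possibly empty. We fix a smooth
section $s_0$ with the following property:
\begin{equation}\label{hypothesis}
\text{$s_0$ is holomorphic near $K$, and $s_0(z)$ is mobile for all $z\notin K$.}
\end{equation}
We also fix a finite set $P\subset K$ and a neighbourhood $O$ of $s_0(K)$.

\subsection{Sections near $s_0$}
Give the smooth complex vector bundle $V:=s_0^\ast T_f$ a hermitian metric and a
holomorphic structure. Denote by $V(r)$ its bundle of closed balls of radius $r$.

\begin{lemma}\label{tube}
For small $r$, there is a smooth open embedding $e$ of a neighbourhood of $V(r)$
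into $Z$, over $C$, that is holomorphic on each fibre and sends the zero section
to $s_0$. Moreover, there is a smooth fibre-preserving map
$a:V(r)\to\Lambda^{0,1}\otimes V$, holomorphic on each fibre, such that
\begin{equation}\label{semilinear}
\db(e\circ u)=d_ue\,\big(\db u+a(u)\big)
\end{equation}
for all $W^{1,4}$ sections $u$ of $V(r)$. Here $d_ue$ is the vertical
differential of $e$ at $u$.
\end{lemma}

\begin{proof}
Choose a finite partition of unity $(\psi_\alpha)$ on $C$ such that $s_0$ maps the
support of $\psi_\alpha$ into a chart $O_\alpha$ of $Z$ with fibre coordinates
$w_\alpha$. The points $x$ that lie in $O_\alpha$ whenever $f(x)$ is in the support
of $\psi_\alpha$ form an open Hausdorff neighbourhood of $s_0(C)$. On it, set
\[ \kappa(x):=\sum_\alpha\psi_\alpha(z)\,(dw_\alpha|_{V_z})^{-1}
   \big(w_\alpha(x)-w_\alpha(s_0(z))\big)\in V_z,\qquad z=f(x). \]
This map is holomorphic on fibres, and its vertical differential along $s_0$ is
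the identity. It is therefore invertible near $s_0(C)$; let $e$ be its inverse.
In local coordinates and a holomorphic frame of $V$, we have
\[ \partial_{\bar z}\big(e(z,u(z))\big)
   =e_v(z,u)\,\partial_{\bar z}u+e_{\bar z}(z,u), \]
which is \eqref{semilinear} with $a=e_v^{-1}e_{\bar z}\,d\bar z$.
\end{proof}

\subsection{The averaged equation}
The support of $a(0)=\db s_0$ is a compact subset of $C\setminus K$. Cover it by
a non-empty finite family of small coordinate discs with closures in
$C\setminus K$, each coordinate being defined beyond the closure of its disc.
By \eqref{hypothesis}, we may assume that each disc $U$ carries $n$ rational
sprays, defined near $s_0(\bar U)$, whose fields form a frame of $V$ over $\bar U$.
List the resulting pairs of a disc and a spray as $(U_i,\Phi_i)$,
$i=1,\dots,N$, so that each disc appears $n$ times.

Shrink $r$ so that $e(V(r)|_K)\subset O$ and so that $\Phi_i$ is defined near
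$e(V(r)|_{\bar U_i})$ for all $i$. There is a $t_0>0$ such that the vertical
differential $d_x\Phi_i(x,t)$ is invertible on this set for $|t|\leq t_0$.
For $v\in V(r)$ above $z\in\bar U_i$ and $|t|\leq t_0$, put
\begin{equation}\label{xi}
\xi_i(v,t):=(d_ve)^{-1}\big(d_x\Phi_i(x,t)\big)^{-1}\partial_t\Phi_i(x,t)\in V_z,
\qquad x=e(v).
\end{equation}
These maps are smooth, and holomorphic in $(v,t)$ for fixed $z$.

Let $\mathcal{L}$ be the space of tuples $\lambda=(\lambda_1,\dots,\lambda_N)$,
where $\lambda_i$ is a smooth $(0,1)$-form with compact support in $U_i$.
We write $\lambda\cdot\xi(u):=\sum_i\lambda_i\,\xi_i(u,0)$ and consider the
operator
\[ \mathcal{F}(u,\lambda):=\db u+a(u)+\lambda\cdot\xi(u). \]
Using the frames and a partition of unity, we find $\lambda^0\in\mathcal{L}$ with
$\mathcal{F}(0,\lambda^0)=0$. The derivative of $\mathcal{F}$ at $(0,\lambda^0)$ is
\[ L(u,\nu)=\db u+Au+\nu\cdot\xi(0), \]
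where $A$ is a smooth $(0,1)$-form with values in $\End_\CC(V)$.
Let $H$ be the space of $W^{1,4}$ sections of $V$ that vanish on $P$.

\begin{lemma}\label{right inverse}
There is a finite-dimensional subspace $\Lambda\subset\mathcal{L}$ such that
$L:H\oplus\Lambda\to L^4(\Lambda^{0,1}\otimes V)$ has a bounded right inverse $G$.
\end{lemma}

\begin{proof}
The operator $\db+A$ is another holomorphic structure on $V$, and it is Fredholm
from $H$ to $L^4$. A continuous functional annihilating its image is given by a
$V^\ast$-valued $(1,0)$-form $\eta$ of class $L^{4/3}$. By Weyl's lemma, $\eta$ is
holomorphic on $C\setminus P$ for the dual structure. The forms $\nu\cdot\xi(0)$
include all smooth $V$-valued $(0,1)$-forms with compact support in $U_1$. If
$\eta$ annihilates them too, then it vanishes on $U_1$, hence everywhere.
Thus finitely many of these forms span the cokernel of $\db+A$. For the
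corresponding $\Lambda$, the operator $L$ is onto and has finite-dimensional
kernel.
\end{proof}

\subsection{Attaching rational curves}
We now replace each form $\lambda_i$ by a large number of simple poles. Fix
compact sets $K_i\subset U_i$ that contain the supports of the $i$-th components
of $\lambda^0$ and of all elements of $\Lambda$. Fix also a norm on $\Lambda$, and
a smooth function $\chi$ with compact support in the unit disc that equals $1$ on
the disc of radius $1/2$. Denote the coordinate on $U_i$ by $z_i$ and its area
element by $dA_i$.

For small $\delta>0$, partition $C$ into measurable cells, each of which contains
an open ball of radius $\delta/2$ and is contained in a ball of radius $\delta$.
The Voronoi cells of a maximal $\delta$-separated set will do. A cell $E$ that
meets $K_i$ is contained in $U_i$. For each such pair $(E,i)$, choose a disc
\[ D_{E,i}=\{\,|z_i-z_{E,i}|<c\delta\,\}\subset E. \]
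If $c>0$ is small enough, independently of $\delta$, all these discs can be taken
to be pairwise disjoint.

Let $\lambda=\lambda^0+\nu$ with $\nu\in\Lambda$ and $|\nu|\leq1$, and write
$\lambda_i=l_i\,d\bar z_i$. Define a smooth map $\tau_i:C\to\PP^1$ by
\[ \tau_i:=\chi\Big(\frac{z_i-z_{E,i}}{c\delta}\Big)\,\frac{b_{E,i}}{z_i-z_{E,i}}
   \quad\text{on } D_{E,i},\qquad
   b_{E,i}:=-\frac1\pi\int_El_i\,dA_i, \]
and by $\tau_i:=0$ outside these discs. (If $b_{E,i}=0$, then $\tau_i=0$ on
$D_{E,i}$.) This map is holomorphic on the inner disc $|z_i-z_{E,i}|<c\delta/2$.
Let $\mu_i=m_i\,d\bar z_i$ be the smooth form that equals $\db\tau_i$ on the annuli
$c\delta/2\leq|z_i-z_{E,i}|<c\delta$ and vanishes elsewhere.
Since $b_{E,i}=O(\delta^2)$, we have
\begin{equation}\label{bounds}
\mu_i=O(1)\qquad\text{and}\qquad\tau_i=O(\delta)\ \text{ on the annuli},
\end{equation}
uniformly in $\delta$ and $\nu$. By the Cauchy--Pompeiu formula,
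\begin{equation}\label{averages}
\int_Em_i\,dA_i=-\pi b_{E,i}=\int_El_i\,dA_i
\end{equation}
for every cell meeting $K_i$; on the other cells, $\mu_i$ and $\lambda_i$ both
vanish. We take $\delta$ so small that $|\tau_i|\leq t_0$ on the annuli. The
expression $\mu_i\,\xi_i(u,\tau_i)$ is then defined there, and we extend it by
zero.

\begin{lemma}\label{graft}
Let $u$ be a $W^{1,4}$ section of $V(r)$ such that
\begin{equation}\label{exact}
\db u+a(u)+\sum_i\mu_i\,\xi_i(u,\tau_i)=0,
\end{equation}
and put $h:=e\circ u$. Then the section $s$ that equals $\Phi_i(h,\tau_i)$ on each
$D_{E,i}$ and $h$ elsewhere is holomorphic.
\end{lemma}

\begin{proof}
The two definitions agree near the boundary of $D_{E,i}$, where $\tau_i=0$, so $s$
is of class $W^{1,4}$. Away from the annuli, \eqref{semilinear} and \eqref{exact}
give $\db h=0$. As $\tau_i$ is holomorphic on the inner discs, $\db s=0$ away from
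the annuli. On the annulus of $D_{E,i}$, the forms $\mu_k$ with $k\neq i$ vanish.
Since $\Phi_i$ is holomorphic, the chain rule, \eqref{semilinear}, and \eqref{xi}
give
\begin{align*}
\db s&=d_x\Phi_i\,(\db h)+\partial_t\Phi_i\;\db\tau_i\\
     &=d_x\Phi_i\,d_ue\,\big(\db u+a(u)+\mu_i\,\xi_i(u,\tau_i)\big)=0.
\qedhere
\end{align*}
\end{proof}

\subsection{Existence of sections}
It remains to solve \eqref{exact}. The forms $\mu_i$ converge to $\lambda_i$ only
weakly, but this is enough because the nonlinear terms involve no derivatives
of $u$.

\begin{theorem}\label{approximation}
Let $s_0$ be a smooth section of a holomorphic submersion $f:Z\to C$ that
satisfies \eqref{hypothesis} for a compact set $K\neq C$. For every finite set
$P\subset K$ and every neighbourhood $O$ of $s_0(K)$, there is a holomorphic
section $s:C\to Z$ such that $s(K)\subset O$ and $s=s_0$ on $P$.
\end{theorem}

\begin{proof}
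For $w=(u,\nu)\in H\oplus\Lambda$, set $\|w\|_0:=\sup|u|+|\nu|$. Suppose that
$\|w\|_0\leq\min(r,1)$, and construct $\tau_i$ and $\mu_i$ from
$\lambda=\lambda^0+\nu$. Equation \eqref{exact} then reads
\[ Lw+Q(w)+R_\delta(w)=0, \]
where
\begin{align*}
Q(w)&:=\big(a(u)+\lambda^0\cdot\xi(u)-Au\big)+\nu\cdot\big(\xi(u)-\xi(0)\big),\\
R_\delta(w)&:=\sum_i\mu_i\big(\xi_i(u,\tau_i)-\xi_i(u,0)\big)
             +\sum_i(\mu_i-\lambda_i)\,\xi_i(u,0).
\end{align*}
It therefore suffices to find a fixed point of $T_\delta:=-G(Q+R_\delta)$.

By Taylor's formula, $\sup|Q(w)|=O(\|w\|_0^2)$, and by \eqref{bounds},
$\sup|R_\delta(w)|=O(1)$. Hence the first component of $T_\delta(w)$ has
$W^{1,4}$ norm at most some constant $c_1$, independent of $w$ and $\delta$.
Since $W^{1,4}$ embeds in $C^0$, we can fix $0<\epsilon\leq\min(r,1)$ such that
$\|GQ(w)\|_0\leq\epsilon/2$ whenever $\|w\|_0\leq\epsilon$. The set
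\[ B:=\{\,w=(u,\nu)\in H\oplus\Lambda\ :\ \|w\|_0\leq\epsilon,\
   \|u\|_{W^{1,4}}\leq c_1\,\} \]
is convex. It is compact for the norm $\|\cdot\|_0$, because $W^{1,4}$ is reflexive
and embeds compactly in $C^0$. In particular, the sections $u$ occurring in $B$
are equicontinuous. We claim that
\begin{equation}\label{claim}
\sup_{w\in B}\|GR_\delta(w)\|_0\to0\quad\text{as }\delta\to0.
\end{equation}

Take sequences $\delta_k\to0$ and $w_k=(u_k,\nu_k)\in B$. The first sum in
$R_{\delta_k}(w_k)$ is uniformly $O(\delta_k)$ by \eqref{bounds}. Pair the second
sum with a continuous $V^\ast$-valued $(1,0)$-form. Its $i$-th term gives an
integral
\[ \int_{U_i}(m_i-l_i)\,g_k\,dA_i, \]
where the functions $g_k$ are uniformly equicontinuous on $U_i$. By
\eqref{averages}, we may subtract a constant from $g_k$ on each cell. The integral
is thus bounded by a fixed multiple of the largest oscillation of $g_k$ on a cell,
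which tends to zero. Being bounded, the sequence $R_{\delta_k}(w_k)$ therefore
converges weakly to zero in $L^4$. As an operator from $L^4$ to
$C^0\oplus\Lambda$, the right inverse $G$ is compact, so
$\|GR_{\delta_k}(w_k)\|_0\to0$. This proves \eqref{claim}.

For small $\delta$, it follows that $T_\delta$ maps $B$ into itself. It is
continuous for $\|\cdot\|_0$, since on the annuli $\mu_i$ and $\tau_i$ depend
affinely on $\nu$. Schauder's theorem gives a fixed point, and Lemma \ref{graft}
gives a holomorphic section $s$. The discs $D_{E,i}$ do not meet $K$, so
$s=e\circ u$ on $K$. Hence $s(K)\subset O$, and $s=s_0$ on $P$ because $u\in H$.
\end{proof}

Taking $K=\emptyset$ and using Lemma \ref{sprays}, we obtain an Oka principle
over compact curves.

\begin{corollary}\label{oka}
Let $f:X\to C$ be a holomorphic submersion of complex manifolds such that every
point of $X$ lies on a very free curve in its fibre. Then $f$ has a holomorphic
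section if and only if it has a continuous one.
\hfill\qedsymbol
\end{corollary}

The fibres need not be algebraic here. For instance, they can be twistor spaces
of self-dual four-manifolds, since twistor lines have normal bundle
$\cO(1)\oplus\cO(1)$ \cite{AHS}.

\section{Rationally connected fibrations}

\subsection{Fibrations over curves}
Let $f:X\to C$ be a rationally connected fibration. A fibre has a component of
multiplicity one if and only if it contains a point where $df\neq0$, and these
are exactly the points that lie on local holomorphic sections. We now show that
there is no further obstruction.

\begin{theorem}\label{main}
Let $f:X\to C$ be a surjective holomorphic map from a compact connected complex
manifold to a compact Riemann surface. Suppose that one smooth fibre is projective
and rationally connected. Then $f$ has a holomorphic section if and only if every
fibre has a component of multiplicity one. In that case, any finitely many
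non-critical points of $f$ in distinct fibres lie on a holomorphic section.
\end{theorem}

\begin{proof}
The condition is clearly necessary; assume that it holds. Let $\Sigma$ be as in
Lemma \ref{good values}, and let $P\subset C$ be the image of the given points.
Choose holomorphic sections near the points of $\Sigma\cup P$, passing through the
given points above $P$. Choose small disjoint closed discs about the points of
$\Sigma\cup P$, inside the domains of these sections. Only countably many points
of $C$ are not good, so we may assume that none lies on the boundary of a disc.
Outside the discs, only finitely many remain. Surround each of these by a further
small closed disc, disjoint from the others, that has good boundary and near which
$f$ has a holomorphic section. Let $K$ be the union of all the discs.

Over the closure of $C\setminus K$, the map $f$ is a smooth fibre bundle, and its
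fibres are connected and simply connected by section \ref{facts} (ii). The base
has real dimension two, so there is no obstruction to extending a section from a
collar of its boundary. We obtain a smooth section $s_0$ of $Z:=\{df\neq0\}$ that
agrees with the chosen holomorphic sections near $K$. It satisfies
\eqref{hypothesis} by section \ref{facts} (i) and Lemma \ref{sprays}. Theorem
\ref{approximation} now gives the required section.
\end{proof}

\begin{corollary}\label{ghs}
A rationally connected fibration has a holomorphic section if it is a submersion.
More generally, it has one if each singular fibre satisfies one of the following
conditions:

(i) over a disc about its image, $f$ is bimeromorphic to a projective family;

(ii) the monodromy around it has non-zero Lefschetz number.
\end{corollary}

\begin{proof}
We must find a local section at each singular fibre. Let $t$ be a coordinate on
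$C$ centred at its image.

In case (i), we may assume that the projective family has smooth total space. Near
$t=0$, it is defined by homogeneous polynomials whose coefficients are convergent
power series. Its generic fibre is smooth, and it is rationally connected by Lemma
\ref{good values}, birational invariance, and section \ref{facts} (iii). By
section \ref{facts} (iv), the family has a formal section. Differentiating shows
that this section meets the central fibre at a non-critical point. The local
holomorphic sections through nearby points fill an open set, so one of them is not
contained in the indeterminacy locus of the bimeromorphic map to $X$. Its image
extends to a local section of $f$.

In case (ii), we may blow up $X$ so that the fibre has normal crossings, since
local sections of the blow-up project to $X$. By A'Campo's formula \cite{AC}, the
Lefschetz number of the monodromy is then the Euler characteristic of the set of
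points of the fibre at which $df\neq0$. This set is therefore not empty.
\end{proof}

In particular, the manifolds of Example \ref{suspension} have sections through any
finite set of points in distinct fibres. Condition (ii) does not require the
singular fibre to be algebraic in any sense. It holds, for example, for a family
of rational surfaces with unipotent local monodromy. For multisections, no
hypothesis on the singular fibres is needed.

\begin{corollary}\label{curves}
Let $f:X\to C$ be any rationally connected fibration. Every finite subset of $X$
is contained in an irreducible compact curve that dominates $C$.
\end{corollary}

\begin{proof}
Enlarge the set to $\{x_1,\dots,x_k\}$ so that it meets every singular fibre.
Through $x_j$, choose a parametrised germ of a curve $\gamma_j$ that is not
contained in a fibre, and let $d_j$ be the local degree of $f\circ\gamma_j$. Take
a connected branched cover $C'\to C$ that has at least $k$ points above each
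$f(x_j)$, all with ramification index divisible by $d=d_1\cdots d_k$. For this,
take a cover of degree at least $k$ that is unramified above the $f(x_j)$, and
then extract the $d$-th root of a meromorphic function with simple zeros at their
preimages.

Let $X'$ be a resolution of $X\times_CC'$ that is an isomorphism above the regular
values of $f$. Near any point $z'$ above $f(x_j)$, the cover factors through
$f\circ\gamma_j$. This gives a local section of $X\times_CC'$ through $(x_j,z')$,
which lifts to $X'$. Thus $X'\to C'$ has local sections everywhere. Choose
distinct points $z'_j$ above the $f(x_j)$. By Theorem \ref{main}, there is a
section of $X'$ whose value at $z'_j$ maps to $x_j$ for all $j$. Its image in $X$
is the required curve.
\end{proof}

\begin{remark}
We do not know whether the local condition of Theorem \ref{main} is automatic at
singular fibres that satisfy neither condition of Corollary \ref{ghs}. It can fail
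if the smooth fibres are covered by very free curves but are not projective.
Indeed, a translation of order two acts freely on the twistor space $F$ of a flat
four-torus. Letting it act on $\PP^1$ by $z\mapsto-z$, we obtain a fibration
$(F\times\PP^1)/\ZZ_2\to\PP^1/\ZZ_2$ with two double fibres.
\end{remark}

\subsection{Higher dimensional bases}
Over a base of any dimension, the preceding results allow one to lift curves.

\begin{proposition}
Let $g:X\to Y$ be a proper, surjective, locally projective map of connected
complex manifolds, with a rationally connected smooth fibre. Then every
holomorphic map $C\to Y$ whose image contains a regular value of $g$ lifts to $X$.
The lift can be prescribed at finitely many points of $C$ that are mapped to
regular values.
\end{proposition}

\begin{proof}
The regular values of $g$ form a connected set, so all smooth fibres are
rationally connected. Resolve the component of $X\times_YC$ that dominates $C$,
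without changing it above the regular values. The result is a rationally connected
fibration whose singular fibres satisfy condition (i) of Corollary \ref{ghs}. It
therefore has a section, and Theorem \ref{main} allows us to prescribe its values.
\end{proof}

Consequently, if two general points of $Y$ lie on a rational curve, then the same
is true of $X$.

\subsection{Birational monodromy}\label{birational}
Finally, we let the monodromy act by birational transformations only. There is
then no compact total space to work with, but Theorem \ref{approximation} does not
require one.

\begin{theorem}\label{picard}
Let $\Gamma$ be a group of automorphisms of a connected Riemann surface $D$ that
acts properly discontinuously with compact quotient. Let $F$ be a rationally
connected projective manifold and $\rho:\Gamma\to\Bir(F)$ a homomorphism. Choose
points $p_1,\dots,p_k\in D$ with trivial stabilisers in distinct orbits, where
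$k\geq1$, and arbitrary points $x_1,\dots,x_k\in F$. Then there is a holomorphic
map $y:D\to F$ such that $y(p_j)=x_j$ for all $j$ and
\begin{equation}\label{equivariance}
y(\gamma z)=\rho(\gamma)\big(y(z)\big)\qquad\text{for all }\gamma\in\Gamma.
\end{equation}
More precisely, for each $\gamma$ and all $z$ outside a discrete set, $\rho(\gamma)$
is a local isomorphism at $y(z)$ and \eqref{equivariance} holds.
\end{theorem}

\begin{proof}
Consider all smooth projective models of the function field of $F$. Glue any two
of them along the largest open sets that are identified by the birational map
between them. The result is a complex manifold $\hat F$, in general not Hausdorff,
on which $\Bir(F)$ acts by automorphisms. Each model is a simply connected open
subset of $\hat F$, and it meets any other model in a dense Zariski open set.
Since a loop lies in finitely many models, van Kampen's theorem shows that
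$\hat F$ is simply connected.

Put $C:=D/\Gamma$, and let $D^0\subset D$ be the set of points with trivial
stabiliser. Then
\[ Z^0:=(D^0\times\hat F)/\Gamma \]
is a holomorphic fibre bundle over the complement of a finite set in $C$. All its
points are mobile by Lemma \ref{sprays}.

We extend $Z^0$ over the missing points. Suppose that $p\in D$ has a stabiliser of
order $m>1$, generated by $\gamma$. Choose a coordinate $z$ at $p$ in which
$\gamma$ acts as multiplication by a primitive $m$-th root of unity $\zeta$.
By equivariant resolution, $\rho(\gamma)$ is an automorphism of some smooth
projective model. This model has no higher cohomology of $\cO$, so $\rho(\gamma)$
has a fixed point on it by the holomorphic Lefschetz formula. On a small polydisc
$W$ about the fixed point, it acts as
$(w_1,\dots,w_n)\mapsto(\zeta^{a_1}w_1,\dots,\zeta^{a_n}w_n)$, with
$a_1,\dots,a_n\geq0$. If $\Delta$ is a small disc in $C$ with coordinate $z^m$,
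then
\[ (z^m,v)\longmapsto\big[z,\,(z^{a_1}v_1,\dots,z^{a_n}v_n)\big] \]
is a well-defined open embedding of $(\Delta\setminus\{0\})\times W$ into $Z^0$.
Use it to attach $\Delta\times W$. Doing so at each missing point gives a
holomorphic submersion $Z\to C$. By the displayed formula, every holomorphic
section of $Z$ defines an equivariant holomorphic map $\hat y:D\to\hat F$.

Take the section $v=0$ near each missing point, and the constant section $x_j$
near the image of $p_j$. Since $\hat F$ is connected and simply connected, these
extend to a continuous section of $Z$, which can be smoothed chart by chart. It
satisfies \eqref{hypothesis}, with $K$ a union of small closed discs about the
points just considered. Theorem \ref{approximation} gives an equivariant
holomorphic map $\hat y:D\to\hat F$ with $\hat y(p_j)=x_j\in F$.

The complement of $F$ in $\hat F$ meets each model in a Zariski closed set. Its
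preimage under $\hat y$ is therefore analytic, and it is discrete because it misses
$p_1$. Near a point of this preimage, $\hat y$ takes values in a single model.
Composing with the birational map from that model to $F$ gives a meromorphic map
from a disc to a projective manifold, which is holomorphic. Thus $\hat y$ agrees
outside a discrete set with a holomorphic map $y:D\to F$. Whenever $\hat y(z)$ and
$\hat y(\gamma z)$ both lie in $F$, the map $\rho(\gamma)$ is a local isomorphism
at $y(z)$ and sends it to $y(\gamma z)$.
\end{proof}

\begin{example}
Let $\Gamma$ be a cocompact Fuchsian group and take $F=\PP^n$, with two distinct
prescribed values in $\CC^n$. For every representation $\rho$ of $\Gamma$ in the
Cremona group, we obtain meromorphic functions $y_1,\dots,y_n$ on the disc, not
all constant, that undergo the substitution $\rho(\gamma)$ when $z$ is replaced by
$\gamma z$. Linear representations give the functional equations of
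Poincar\'{e} \cite{Po}. Those of Picard \cite{Pi} correspond instead to $D=\CC$ and
a lattice $\Gamma$, one generator of which acts trivially on $\PP^n$.
\end{example}

\end{document}
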